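\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\eps}{\epsilon}
\newcommand{\Tg}{T_{\mathrm{gel}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Sharpness of the gelation transition]{Sharpness of the gelation transition in Smoluchowski's equation and the Marcus--Lushnikov process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Norris \cite{norris} showed that Smoluchowski's coagulation equation has a unique, mass conserving solution until the time $T_*$ at which its second moment blows up. Escobedo, Mischler and Perthame \cite{emp} showed that for kernels such as $(xy)^{\alpha}$, $1/2<\alpha\le1$, every solution starts to lose mass at some finite time $\Tg$. The two times have long been expected to agree. We prove that $\Tg=T_*$ for every continuous kernel that is homogeneous of degree $\lambda\in(1,2]$, positive on the diagonal, and of at most linear growth in the larger mass. We also show that the largest particle of the Marcus--Lushnikov process with $N$ particles has mass $L_1(t)=O(\log N)$ for $t<T_*$ and $L_1(t)=\Omega(N)$ for $t>T_*$, with high probability. For a class of kernels that includes $(xy)^\alpha$, $1/2<\alpha<1$, we prove that $L_1(T_*-\eps)=O(\eps^{-A}\log N)$ and $L_1(T_*+\eps)=\Omega(\eps^AN)$ for all $\eps\in(0,T_*]$ simultaneously, where $A$ is a constant.
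\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Coagulation models describe a large population of particles that merge in pairs, at a rate determined by their masses. If the rate grows quickly enough with the masses, a particle of macroscopic size forms in finite time. This is known as gelation. Surveys of the subject can be found in \cite{aldous99,laurencot}.

We begin with the stochastic model. Let $K:(0,\infty)^2\to[0,\infty)$ be symmetric and measurable. The Marcus--Lushnikov process with kernel $K$ evolves as follows.\\
\phantom{m}\hskip15pt At time zero there are $N$ particles, each of mass one.\\
\phantom{m}\hskip15pt Each pair of particles, of masses $x$ and $y$ say, merges at rate $K(x,y)/N$\\
\phantom{m}\hskip15pt into one particle of mass $x+y$.\\
If $x_1,x_2,\ldots$ are the masses at time $t$, we write $L_1(t)=\max_ix_i$ and $c^N_t=N^{-1}\sum_i\delta_{x_i}$. For $K(x,y)=xy$, the masses are the component sizes of the Erd\H{o}s--R\'enyi process.

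The corresponding deterministic model is Smoluchowski's equation. Write $\la f,c\ra=\int f\,dc$ and $\Delta f(x,y)=f(x+y)-f(x)-f(y)$. The equation reads
\begin{equation}\label{eq:smol}
\la f,c_t\ra=\la f,c_0\ra+\int_0^t\la f,Q(c_u)\ra\,du,\qquad
\la f,Q(c)\ra:=\frac12\iint K(x,y)\Delta f(x,y)\,c(dx)c(dy).
\end{equation}
All our kernels satisfy $K(x,y)\le\kappa(1+x)(1+y)$ for a constant $\kappa$. By a \emph{solution} we mean a measurable family $(c_t)$ of nonnegative measures on $(0,\infty)$ such that $\la1+x,c_t\ra$ is locally bounded and \eqref{eq:smol} holds for all bounded measurable $f$. This covers both the discrete and the continuous equation. Let $M_q(t)=\la x^q,c_t\ra$. We always normalize so that $M_1(0)=1$. The functions $M_0$ and $M_1$ are nonincreasing, and the gelation time of a solution is
$$\Tg=\inf\{t:\ M_1(t)<1\}.$$

A solution is called \emph{strong} if $M_2$ is locally integrable. Norris proved the following (Theorem 2.1 and Section 4 of \cite{norris}, with $\varphi(x)=\sqrt\kappa(1+x)$).\\
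(N1) If $M_0(0)+M_2(0)<\infty$, there is a maximal strong solution, defined on an interval $[0,T_*)$ with $T_*\ge(\kappa\la(1+x)^2,c_0\ra)^{-1}$. It conserves mass, and any other solution starting from $c_0$ agrees with it as long as both are defined.\\
(N2) If $c_0=\delta_1$, $t_1<T_*$ and $k\in\mathbb N$, then $\sup_{t\le t_1}|c^N_t(\{k\})-c_t(\{k\})|\to0$ in probability.\\
Restarting (N1) at time $t$ shows that $M_2(t)\to\infty$ as $t\uparrow T_*$ whenever $T_*<\infty$. Thus $T_*$ is the blow-up time of the second moment, and $T_*\le\Tg$.

Gelation in finite time was established by Jeon \cite{jeon} and by Escobedo, Mischler and Perthame \cite{emp} for kernels such as $(xy)^\alpha$ with $\alpha>1/2$. Andreis, Iyer and Magnanini \cite{aim} and Fournier \cite{fournier} extended this to homogeneous kernels of degree larger than one that do not vanish on the diagonal; see also \cite{rez}. These results do not locate $\Tg$. They leave open the possibility of an interval $(T_*,\Tg)$ on which mass is conserved, the second moment is infinite and the solution is not unique. In the physics literature it is customary to identify the two times (see for example \cite{hez}). Their equality is the analogue of the sharpness of the phase transition in percolation \cite{ab,menshikov}. It has been proved for kernels of multiplicative or bilinear type \cite{norris2,hp}. To our knowledge it was open for $(xy)^\alpha$, for every $\alpha\in(1/2,1)$.

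For the particle system, showing that the giant particle is born at the gelation time is one of the open problems in the survey of Aldous \cite{aldous99}. Aldous \cite{aldous98} studied the largest particle for a special family of kernels for which one moment solves a closed equation. Fournier and Lauren\c{c}ot \cite{fl09} treated kernels comparable to $x^\alpha y+xy^\alpha$, and showed that the largest particle becomes macroscopic at the gelation time of a subsequential limit. That time is a priori random, and they note that they could not extend Aldous's result on the largest particle before gelation.

In this work we prove that $\Tg=T_*$ (Theorem \ref{thm:smol}), and that $L_1$ passes from logarithmic to linear order at this time (Theorem \ref{thm:ML}). For the upper bounds on $L_1$ we adapt the argument by which Sen \cite{sen} bounded the largest subcritical component of the Bohman--Frieze process. There, the random rates are replaced on a likely event by slightly larger deterministic ones. An exponential moment of the cluster volume is then bounded, at a scale tied to the distance from criticality, by means of a weight that is a supersolution with some room to spare. The spare room absorbs the nonlinear terms of the exponential.

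We follow the same plan for these bounds, but for a general kernel there is no branching operator whose spectral gap could supply the room. We create it by letting the scale of the weight grow with time (Lemma \ref{lem:weight}). The part of the spectral gap is played by a tail bound that holds for as long as mass is conserved (Lemma \ref{lem:tail}). This bound turns out to be just strong enough to keep the scale finite.

Section \ref{sec:results} contains the statements. The deterministic results are proved in Section \ref{sec:det} and the stochastic ones in Section \ref{sec:stoch}, which ends with some examples.

\section{Main Results}\label{sec:results}
Fix $\lambda\in(1,2]$, $\nu\in[0,1]$, $\kappa\ge1$ and $r\in(1,2]$, and put $\mu=\lambda-\nu$. We assume throughout that
\begin{align}
K(x,y)&\le\kappa\,x^{\mu}y^{\nu}&&\text{for }x\le y,\label{eq:K1}\\
K(x,y)&\ge\kappa^{-1}x^{\lambda}&&\text{for }x\le y\le rx.\label{eq:K2}
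\end{align}
The upper bound is weakest when $\nu=1$, and the lower bound is required only near the diagonal. For a measure $c$, let
$$F_c(k)=\int_{[k,\infty)}x\,c(dx),\qquad B(c)=\sup_{k>0}k^{\lambda-1}F_c(k).$$
For a solution we write $F(k,t)=F_{c_t}(k)$ and $B(t)=B(c_t)$.

\begin{theorem}\label{thm:smol}
Suppose that $M_0(0)+M_p(0)<\infty$ for some $p\ge2$ with $p>\lambda$. Then $T_*<\infty$, and every solution defined beyond $T_*$ satisfies
$$\Tg=T_*.$$
In particular, the solution is unique up to its gelation time. For every $q\in[\lambda,p]$, the moment $M_q$ is locally bounded on $[0,T_*)$ and tends to infinity as $t\uparrow T_*$.
\end{theorem}

When $\nu<1$ we obtain polynomial bounds on both sides of $T_*$, and the exact order of $B$.

\begin{theorem}\label{thm:rates}
In the setting of Theorem \ref{thm:smol}, suppose that $\nu<1$. There are positive constants $A$ and $C$ such that, for all $\eps\in(0,T_*]$,
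$$\frac1{C\eps}\le B(T_*-\eps)\le\frac C\eps,\qquad M_p(T_*-\eps)\le C\eps^{-A},\qquad 1-M_1(T_*+\eps)\ge\frac{\eps^A}C.$$
The last bound holds for every solution defined at time $T_*+\eps$.
\end{theorem}

We turn to the Marcus--Lushnikov process. In the next two theorems, $T_*$ refers to $c_0=\delta_1$.

\begin{theorem}\label{thm:ML}
There are positive constants $A$ and $C$ and a function $s:[0,T_*)\to[1,\infty)$, with $\log s(t)\le C(T_*-t)^{-A}$ in general and $s(t)\le C(T_*-t)^{-A}$ if $\nu<1$, such that the following hold as $N\to\infty$.\\
(i) For every $t<T_*$, $\PR(L_1(t)\le3s(t)\log N)\to1$.\\
(ii) For every $t>T_*$ there is $\delta>0$ such that $\PR(L_1(t)\ge\delta N)\to1$.
\end{theorem}

To let $t$ approach $T_*$ as $N$ grows, we assume in addition that
\begin{equation}\label{eq:K3}
|K(x,y)-K(x-1,y)|\le\kappa\,x^{-1}(x\wedge y)^\mu(x\vee y)^\nu\quad\text{for all integers }x\ge2,\ y\ge1.
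\end{equation}

\begin{theorem}\label{thm:window}
Suppose that $\nu<1$ and that \eqref{eq:K3} holds. There are positive constants $A$ and $C$ such that, with probability tending to one,
$$L_1(T_*-\eps)\le C\eps^{-A}\log N\quad\text{and}\quad L_1(T_*+\eps)\ge C^{-1}\eps^AN\qquad\text{for all }\eps\in(0,T_*].$$
\end{theorem}

\begin{remark}
Theorem \ref{thm:window} shows that, for any $\delta\in(0,1/2)$, the largest mass grows from $N^\delta$ to $N^{1-\delta}$ inside a window around $T_*$ whose width is a negative power of $N$. Our exponents $A$ are not sharp, and we make no claim about uniqueness or about the smaller particles after $T_*$.

Some restriction like $\nu\le1$ is needed, since superlinear growth in the larger mass leads to instantaneous gelation \cite{carr}.
\end{remark}

\section{Proofs for Smoluchowski's equation}\label{sec:det}
Below, $A$, $C$ and $C'$ stand for positive constants that may depend on $K$, $c_0$ and $p$ and may differ between occurrences. Constants that are used again later carry a subscript.

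\subsection{Connection between the loss of mass and the tail of the solution}
For a solution $(c_t)$ and $k>0$, let
$$G(k,t)=1-\la x\I_{\{x<k\}},c_t\ra=F(k,t)+1-M_1(t).$$
This is the mass that has reached size $k$, including the mass that has been lost. It lies in $[0,1]$ and is nonincreasing in $k$. Taking $f(x)=x\I_{\{x<k\}}$ in \eqref{eq:smol} gives, for $t<t'$,
\begin{equation}\label{eq:flux}
G(k,t')-G(k,t)=\int_t^{t'}\iint xK(x,y)\I_{\{x<k\le x+y\}}\,c_u(dx)c_u(dy)\,du.
\end{equation}
So $G$ is nondecreasing in time.

The first step of the next proof is the flux estimate of \cite{emp}, in the near-diagonal form of \cite{fournier}. It gives a tail of order $k^{(1-\lambda)/2}$ on average in time. The second step doubles this exponent, which is what we need.

\begin{lemma}\label{lem:tail}
There is a constant $C_2$ such that every solution defined on $[0,T]$ satisfies
$$G(k,t)\le\max\Big\{2(1-M_1(T)),\ \frac{C_2\,k^{1-\lambda}}{T-t}\Big\}\qquad\text{for all }k>0,\ t<T.$$
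In particular, if $M_1(T)=1$, then $B(t)\le C_2/(T-t)$ for $t<T$.
\end{lemma}
\begin{proof}
Let $k_j=kr^j$ for $j\ge0$, and let $m_j(u)$ be the mass of $c_u$ in $I_j=[k_j,k_{j+1})$. If $x,y\in I_j$, then $x+y\ge k_{j+1}$ and $K(x,y)\ge\kappa^{-1}k_j^\lambda$. Also $c_u(I_j)\ge m_j(u)/k_{j+1}$. Hence \eqref{eq:flux} gives, for $u<u'\le T$,
$$\frac{k_j^{\lambda-1}}{\kappa r}\int_u^{u'}m_j(v)^2\,dv\le G(k_{j+1},u')\le G(k,u').$$
Applying the Cauchy--Schwarz inequality and summing over $j$, we get
\begin{equation}\label{eq:avg}
\int_u^{u'}F(k,v)\,dv\le C_1\big((u'-u)\,G(k,u')\,k^{1-\lambda}\big)^{1/2},\qquad C_1=\frac{\sqrt{\kappa r}}{1-r^{(1-\lambda)/2}}.
\end{equation}

Now suppose that $G(k,t)>2(1-M_1(T))$. By monotonicity, $F(k,v)\ge G(k,v)/2$ for all $v\in[t,T]$. Let
$$S=\sup_{t\le u<T}(T-u)G(k,u)\le T.$$
For $u\in[t,T)$, apply \eqref{eq:avg} with $u'=(u+T)/2$. Since $u'-u=T-u'$, we obtain
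$$\tfrac14(T-u)G(k,u)\le\int_u^{u'}F(k,v)\,dv\le C_1(Sk^{1-\lambda})^{1/2}.$$
Therefore $S\le4C_1(Sk^{1-\lambda})^{1/2}$, and the lemma holds with $C_2=16C_1^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smol}}
We first introduce the weights. Fix $\theta\in\{0,1\}$. For a scale $s>0$ and a cutoff $R\in[s,\infty]$, define
$$g(x)=s^{\lambda-p}x^{p-1}e^{\theta x/s},\qquad\psi(x)=\psi_{s,R}(x)=\int_0^xg(z\wedge R)\,dz,\qquad\chi(x)=\int_0^{x\wedge R}e^{\theta z/s}\,dz.$$
The function $\psi$ is convex, so $\Delta\psi\ge0$. The choice $\theta=0$ will give polynomial moments and the choice $\theta=1$ exponential ones. For a measure $c$, put
$$H(c)=\sup_{0<y\le s}\,y^{\nu-1}\int_{(0,y]}x^{\mu+1}c(dx),\qquad J(c)=\int_{(s,\infty)}x^{\lambda-1}\chi(x)\,c(dx).$$

\begin{lemma}\label{lem:weight}
Let $a=1-\lambda/p$. The following hold.\\
(i) $s\,\partial_s\psi(y)\le-a\,y\psi'(y)$ for all $y>0$.\\
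(ii) $\la\psi,Q(c)\ra\le2^{p-1}\kappa\,\big(2H(c)+J(c)\big)\,\la y\psi'(y),c\ra$.\\
(iii) $x^{\lambda-1}\chi(x)\le2^p\big(s/(x\wedge R)\big)^{p-\lambda}\psi(x)$ for $x>s$. In particular, $J(c)\le2^p\la\psi,c\ra$.\\
(iv) If $\nu<1$, then $H(c)\le2B(c)/(1-\nu)$. If $\nu=1$, $s\ge1$ and $\la x,c\ra\le1$, then $H(c)\le1+B(c)\log s$.
\end{lemma}

We postpone the proof to Section \ref{sec:weight}. The same factor $y\psi'(y)$ appears in (i) and (ii). So an increase of the scale can pay for the whole nonlinear term: if $s=s(t)$ is nondecreasing and $C^1$, and $R$ is fixed, then
\begin{equation}\label{eq:super}
\la\partial_t\psi,c\ra+\la\psi,Q(c)\ra\le\la y\psi',c\ra\Big[2^{p-1}\kappa\big(2H(c)+J(c)\big)-a\frac{s'}s\Big].
\end{equation}

Let $(c_t)_{t<T_*}$ be the strong solution, and let $b$ be a continuous function on $[0,T_*)$ with $B(t)\le b(t)$. Suppose that $Y_0:=\la\psi_{1,\infty},c_0\ra$ is finite. Define $s(t)$ by $s(0)=1$ and
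\begin{equation}\label{eq:scale}
a\frac{s'}{s}=2^{p-1}\kappa\,(2h+2^pY_0+2),\qquad
h(t)=\begin{cases}2b(t)/(1-\nu),&\text{if }\nu<1,\\ 1+b(t)\log s(t),&\text{if }\nu=1.\end{cases}
\end{equation}
In both cases this is a linear equation for $\log s$. Hence $s$ is finite on $[0,T_*)$, and it is bounded if $b$ is bounded and $T_*<\infty$. With this choice, \eqref{eq:super} becomes
\begin{equation}\label{eq:super2}
\la\partial_t\psi,c\ra+\la\psi,Q(c)\ra\le2^{p-1}\kappa\,\la y\psi',c\ra\big[2(H(c)-h)+J(c)-2^pY_0-2\big].
\end{equation}

\begin{lemma}\label{lem:moment}
For all $t<T_*$, we have $H(c_t)\le h(t)$ and $\la\psi_{s(t),\infty},c_t\ra\le Y_0$.
\end{lemma}
\begin{proof}
The first bound is Lemma \ref{lem:weight}(iv). For the second, fix $t_1<T_*$ and a finite $R\ge s(t_1)$, and let $Y(t)=\la\psi_{s(t),R},c_t\ra$ for $t\le t_1$. The function $\psi_{s(t),R}(x)-g(R)x$ and its time derivative are bounded, and $\la x,c_t\ra=1$. Thus \eqref{eq:smol} and Fubini's theorem show that $Y$ is absolutely continuous, with
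$$Y'=\la\partial_t\psi,c_t\ra+\la\psi,Q(c_t)\ra\quad\text{almost everywhere}.$$
By \eqref{eq:super2} and Lemma \ref{lem:weight}(iii), $Y'\le0$ almost everywhere on the set where $Y\le Y_0+2^{1-p}$. Since $Y(0)\le Y_0$, it follows that $Y\le Y_0$ on $[0,t_1]$. Now let $R\to\infty$ and use monotone convergence.
\end{proof}

We can now prove the theorem. Choose $k$ with $F(k,0)>0$. Lemma \ref{lem:tail} gives $T\le C_2k^{1-\lambda}/F(k,0)$ for every $T<T_*$, so $T_*$ is finite. Letting $T\uparrow T_*$ in the same lemma, we get
\begin{equation}\label{eq:Bupper}
B(t)\le\frac{C_2}{T_*-t}\qquad\text{for }t<T_*.
\end{equation}
Take $\theta=0$. Then $\psi_{s,\infty}(x)=s^{\lambda-p}x^p/p$, and Lemma \ref{lem:moment} says that
\begin{equation}\label{eq:Mp}
M_p(t)\le M_p(0)\,s(t)^{p-\lambda}
\end{equation}
for any admissible choice of $b$. The choice $b(t)=C_2/(T_*-t)$ shows that $M_p$ is locally bounded on $[0,T_*)$, and so is $M_q\le1+M_p$ for $1\le q\le p$. For this choice, solving \eqref{eq:scale} gives
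\begin{equation}\label{eq:sbound}
s(t)\le C(T_*-t)^{-A}\ \text{ if }\nu<1,\qquad\log s(t)\le C(T_*-t)^{-A}\ \text{ if }\nu=1.
\end{equation}

Suppose that $B$ were bounded on $[0,T_*)$. Then we could take $b$ constant, and \eqref{eq:Mp} would make $M_2$ bounded on $[0,T_*)$, which is false. Since $F=G$ before $T_*$, the function $B$ is nondecreasing there. Hence
\begin{equation}\label{eq:Binf}
B(t)\to\infty\qquad\text{as }t\uparrow T_*.
\end{equation}
For $q\ge\lambda$ we have $B\le\max\{1,M_q\}$, so $M_q(t)\to\infty$ as well.

Finally, consider any solution defined at some time $T>T_*$. By (N1) it agrees with the strong solution before $T_*$. If $M_1(T)=1$, then Lemma \ref{lem:tail} gives $B(t)\le C_2/(T-T_*)$ for all $t<T_*$, contradicting \eqref{eq:Binf}. So $M_1(T)<1$ for every such $T$, that is, $\Tg=T_*$. Uniqueness at the time $T_*$ itself follows because solutions are continuous in total variation. \qed

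\subsection{Proof of Theorem \ref{thm:rates}}
The upper bounds on $B$ and $M_p$ are \eqref{eq:Bupper}, \eqref{eq:Mp} and \eqref{eq:sbound}. For the lower bound on $B$, take $\theta=0$ and $s=R=k$, constant in time. Let $Y_k(t)=\la\psi_{k,k},c_t\ra$ and $\overline B=\sup_{k>0}Y_k$. From the definition of $\psi=\psi_{k,k}$,
$$\psi(x)\le x\psi'(x)=k^{\lambda-p}x(x\wedge k)^{p-1}\le p\,\psi(x).$$
Consequently
$$\frac{k^{\lambda-1}F(k,t)}p\le Y_k(t)\le k^{\lambda-p}\int_0^k(p-1)z^{p-2}F(z,t)\,dz\le\frac{p-1}{p-\lambda}B(t),$$
so $\overline B$ and $B$ are comparable. As in the proof of Lemma \ref{lem:moment}, $Y_k'=\la\psi,Q(c_t)\ra$. Parts (ii)--(iv) of Lemma \ref{lem:weight} now give $0\le Y_k'\le C\overline B^{\,2}$, uniformly in $k$. Hence $\overline B$ is locally Lipschitz on $[0,T_*)$ and $(1/\overline B)'\ge-C$. By \eqref{eq:Binf}, $1/\overline B(t)\le C(T_*-t)$, as required.

It follows that for each $\eta\in(0,T_*]$ there is $k=k(\eta)$ such that $\alpha=\alpha(\eta):=F(k,T_*-\eta)$ satisfies
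\begin{equation}\label{eq:goodk}
k^{\lambda-1}\alpha\ge\frac1{C_3\eta},\qquad k\le C\eta^{-A},\qquad\alpha\ge C^{-1}\eta^A.
\end{equation}
Indeed, the second inequality follows from the first because $k^{\lambda-1}\alpha\le k^{\lambda-p}M_p(T_*-\eta)$, and the third follows from the first two.

Given $\eps\in(0,T_*]$, let $\eta=\min\{T_*,\eps/(2C_2C_3)\}$. Then $\alpha>C_2k^{1-\lambda}/\eps$. Lemma \ref{lem:tail}, with $t=T_*-\eta$ and $T=T_*+\eps$, forces $1-M_1(T_*+\eps)\ge\alpha/2$. By \eqref{eq:goodk}, this is at least a constant multiple of $\eps^A$. \qed

\subsection{Proof of Lemma \ref{lem:weight}}\label{sec:weight}
(i) We have $-s\,\partial_sg(z)=(p-\lambda+\theta z/s)g(z)$ and $(zg(z))'=(p+\theta z/s)g(z)$. Thus $-s\,\partial_sg(z)\ge a\,(zg(z))'$, and integrating proves the claim for $y\le R$. For $y>R$, the quantity $-s\,\partial_s\psi(y)$ has the additional term
$$(y-R)(p-\lambda+\theta R/s)g(R)\ge a(y-R)g(R),$$
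and $\psi'(y)=g(R)$. The claim follows.

(ii) Let $x\le y$. For $0\le z\le x$, the number $(y+z)\wedge R$ is at most $2(y\wedge R)$ and at most $(y\wedge R)+z$. Hence $\psi'(y+z)\le2^{p-1}e^{\theta z/s}\psi'(y)$. Moreover $\psi'(y+z)=\psi'(z)$ when $z\ge R$. Therefore
$$0\le\Delta\psi(x,y)=\int_0^x\big(\psi'(y+z)-\psi'(z)\big)dz\le2^{p-1}\chi(x)\psi'(y).$$
By symmetry and \eqref{eq:K1},
$$\la\psi,Q(c)\ra\le2^{p-1}\kappa\int y\psi'(y)\Big[y^{\nu-1}\int_{(0,y]}x^\mu\chi(x)\,c(dx)\Big]c(dy).$$
For $x\le s$ we have $\chi(x)\le2x$. Since $y^{\nu-1}\le(y\wedge s)^{\nu-1}$, these $x$ contribute at most $2H(c)$ to the bracket. For $s<x\le y$ we have $y^{\nu-1}x^\mu\le x^{\lambda-1}$, so these $x$ contribute at most $J(c)$.

(iii) For $x\le R$,
$$\psi(x)\ge\int_{x/2}^xg(z)\,dz\ge s^{\lambda-p}(x/2)^{p-1}\chi(x)/2,$$
which is the claim. For $x>R$, convexity gives $\psi(x)\ge(x/R)\psi(R)$, while $x^{\lambda-1}\chi(x)\le(x/R)R^{\lambda-1}\chi(R)$ because $\lambda\le2$. So this case follows from the case $x=R$.

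(iv) Since $0<\mu\le2$ and $\mu-\lambda=-\nu$,
$$\int_{(0,y]}x^{\mu+1}c(dx)\le\int_0^y\mu z^{\mu-1}F_c(z)\,dz\le\mu B(c)\int_0^yz^{-\nu}dz.$$
This proves the bound for $\nu<1$. If $\nu=1$, then $\mu\le1$. In the middle integral we then use $F_c(z)\le1$ for $z\le1$, and $F_c(z)\le B(c)z^{-\mu}$ for $z>1$. \qed

\section{Proofs for the Marcus--Lushnikov process}\label{sec:stoch}
In this section $c_0=\delta_1$, so all measures live on the positive integers and we write $c(k)$ for $c(\{k\})$. We take
$$p=3,\qquad\theta=1,\qquad R=\infty,\qquad b(t)=C_2/(T_*-t).$$
Then $Y_0=e-2<1$. Let $s(t)$ be given by \eqref{eq:scale}. It satisfies \eqref{eq:sbound}, and it is the function that appears in Theorem \ref{thm:ML}. Define
$$\rho_t=\max_{k\ge1}|c^N_t(k)-c_t(k)|.$$
Since $c_t^N(k)$ and $c_t(k)$ are at most $1/k$, (N2) shows that
\begin{equation}\label{eq:lln}
\sup_{t\le t_1}\rho_t\to0\quad\text{in probability, for each }t_1<T_*.
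\end{equation}
Both measures have mass one, so for $t<T_*$ and $k>0$,
\begin{equation}\label{eq:Fdiff}
|F_{c^N_t}(k)-F(k,t)|\le k^2\rho_t.
\end{equation}

We need two lemmas. The first is the exponential moment bound for the particle system.

\begin{lemma}\label{lem:exp}
Let $t_1<T_*$, $N\ge2$ and $1\le\omega\le\sqrt N$. Define
$$\tau_1=\inf\big\{t:\ \rho_t>\big(3\omega^2e^\omega s(t_1)^3\big)^{-1}\big\}.$$
With probability at least $1-8/\omega$, we have $L_1(t)\le3s(t)\log N$ for all $t\le t_1\wedge\tau_1$.
\end{lemma}
\begin{proof}
Write $\psi=\psi_{s(t),\infty}$ and $Y^N_t=\la\psi,c^N_t\ra$. Then $Y_0^N=Y_0$. Since $\Delta\psi\ge0$, the drift of $Y^N$ is
$$\la\partial_t\psi,c^N_t\ra+\frac1{N^2}\sum_{i<j}K(x_i,x_j)\Delta\psi(x_i,x_j)\le\la\partial_t\psi,c^N_t\ra+\la\psi,Q(c^N_t)\ra.$$
Let $\tau_2=\inf\{t:Y^N_t>\omega/8\}$. We claim that the bracket in \eqref{eq:super2}, evaluated at $c=c^N_t$, is nonpositive for $t<t_1\wedge\tau_1\wedge\tau_2$.

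Write $J=J_1+J_2$, where $J_1$ is the contribution of the masses $x\le\omega s$. The quantities $H$ and $J_1$ involve only finitely many masses, and
$$|H(c^N_t)-H(c_t)|\le s^3\rho_t,\qquad|J_1(c^N_t)-J_1(c_t)|\le\omega^2e^\omega s^3\rho_t.$$
By Lemmas \ref{lem:weight}(iii) and \ref{lem:moment}, $H(c_t)\le h$ and $J_1(c_t)\le8Y_0$. So before $\tau_1$,
$$2(H(c^N_t)-h)+J_1(c^N_t)-8Y_0\le1.$$
Lemma \ref{lem:weight}(iii) also gives $J_2(c^N_t)\le8\omega^{\lambda-3}Y^N_t$, which is at most $1$ before $\tau_2$. This proves the claim.

Thus $Y^N$, stopped at $t_1\wedge\tau_1\wedge\tau_2$, is a nonnegative supermartingale, and
$$\PR(\tau_2\le t_1\wedge\tau_1)\le8Y_0/\omega\le8/\omega.$$
Outside this event, $\psi(L_1(t))\le NY^N_t\le\omega N/8$ for all $t\le t_1\wedge\tau_1$. For $x\ge s\ge1$ we have $\psi(x)\ge\frac x2g(\frac x2)\ge\frac18e^{x/(2s)}$. Hence $L_1(t)\le\max\{s,2s\log(\omega N)\}\le3s\log N$.
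\end{proof}

The second lemma is the stochastic counterpart of Lemma \ref{lem:tail}. Arguments of this kind go back to Jeon \cite{jeon}; see also \cite{rez,aim}, and Lemma 4 of \cite{rw} for random graph processes. We need the precise dependence on $k$ and $\alpha$. Put $\beta=(\lambda-1)/2$ and $\delta_0=(r-1)/(2r^2)$.

\begin{lemma}\label{lem:cascade}
There is a constant $C_4$ with the following property. Start the process from any configuration of total mass $N$ in which the particles of mass at least $k$ carry total mass at least $\alpha N>0$. Then
$$\PR\big(L_1(C_4k^{1-\lambda}/\alpha)<\delta_0\alpha N\big)\le2\alpha^{-1}(k/N)^\beta.$$
\end{lemma}
This is proved in Section \ref{sec:cascade}.

\subsection{Proof of Theorem \ref{thm:ML}}
For (i), apply Lemma \ref{lem:exp} with $t_1=t$ and $\omega$ fixed. By \eqref{eq:lln}, $\PR(\tau_1\le t)\to0$. Hence
$$\limsup_{N\to\infty}\PR(L_1(t)>3s(t)\log N)\le8/\omega,$$
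and $\omega$ is arbitrary.

For (ii), use \eqref{eq:Binf} to choose $u<T_*$ and $k$ such that $\alpha:=F(k,u)/2$ satisfies $C_4k^{1-\lambda}/\alpha<t-T_*$. By \eqref{eq:lln} and \eqref{eq:Fdiff}, $F_{c^N_u}(k)\ge\alpha$ with probability tending to one. The Markov property at time $u$ and Lemma \ref{lem:cascade} then give $\PR(L_1(t)\ge\delta_0\alpha N)\to1$. \qed

\subsection{Proof of Theorem \ref{thm:window}}
We need a version of \eqref{eq:lln} that remains valid close to $T_*$. Let $\gamma\in(0,1/40]$ be a small constant, and set
$$L=N^{1/20},\qquad t_1=T_*-N^{-\gamma},\qquad\tau=t_1\wedge\inf\{t:\ \rho_t>N^{-1/4}\text{ or }L_1(t)>L\}.$$

\begin{lemma}\label{lem:stab}
If $\gamma$ is small enough, then $\PR(\sup_{t\le\tau}\rho_t\le N^{-1/4}/2)\to1$.
\end{lemma}

We compare the two measures through their tails, as in \cite{fl06,cf}. The point here is that the growth rate of the distance is bounded by $B$. By \eqref{eq:Bupper}, Gronwall's inequality then costs only a power of $T_*-t$.

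\begin{proof}
Let $d=c^N_t-c_t$, $\bar c=(c^N_t+c_t)/2$ and $D_t(k)=\sum_{j\ge k}d(j)$. By Lemma \ref{lem:moment}, $c_t$ has an exponential moment that is bounded on $[0,t_1]$. So all sums below converge absolutely. For $t<\tau$, we use \eqref{eq:Fdiff} for $k\le L$ and $F_{c^N_t}(k)=0$ for $k>L$ to get $B(c^N_t)\le b(t)+L^3N^{-1/4}$. Thus, for large $N$,
\begin{equation}\label{eq:Bbar}
B(\bar c)\le b(t)+1\le L.
\end{equation}

\emph{The noise.} Write $f_k=\I_{[k,\infty)}$, and define $Z_t(k)$ by
$$\la f_k,c^N_t\ra=\la f_k,c_0\ra+\int_0^t\la f_k,Q(c^N_u)\ra\,du+Z_t(k).$$
Then $Z(k)$ is a martingale minus the diagonal term $\frac1{2N}\int_0^t\sum_xK(x,x)\Delta f_k(x,x)c^N_u(x)\,du$. We have $|\Delta f_k|\le1$, and there are fewer than $N$ mergers. So the martingale has quadratic variation at most $1/N$. Up to time $\tau$, the diagonal term is at most $CL/N$ in absolute value, and $Z(k)=0$ for $k>2L$. Let $\|Z\|=\sum_k\sup_{t\le\tau}|Z_t(k)|$. Doob's inequality gives $\E\|Z\|\le CLN^{-1/2}$, and therefore
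\begin{equation}\label{eq:noise}
\PR(\|Z\|\le L^2N^{-1/2})\to1.
\end{equation}

\emph{The drift.} For a function $f$ on $\{0,1,\ldots\}$ with $f(0)=0$, let $\nabla f(x)=f(x)-f(x-1)$ and
$$\mathcal Af(x)=\sum_yK(x,y)\Delta f(x,y)\,\bar c(y),\qquad\mathcal Af(0)=0.$$
Suppose that $|\nabla f|\le1$. By the symmetry of $K$ and summation by parts,
\begin{equation}\label{eq:parts}
\la f,Q(c^N_t)\ra-\la f,Q(c_t)\ra=\la\mathcal Af,d\ra=\sum_{x\ge1}\nabla\mathcal Af(x)\,D_t(x).
\end{equation}
Further, $\nabla\mathcal Af=U_1+U_2$, where $U_2(1)=0$ and
\begin{align*}
U_1(x)&=\sum_yK(x,y)\big(\nabla f(x+y)-\nabla f(x)\big)\bar c(y),\\
U_2(x)&=\sum_y\big(K(x,y)-K(x-1,y)\big)\Delta f(x-1,y)\,\bar c(y)\qquad(x\ge2).
\end{align*}
Since $K(x,y)\le\kappa xy$ on the integers, $|U_1(x)|\le2\kappa x$. Next, $|\Delta f(x-1,y)|\le2(x\wedge y)$. Hence \eqref{eq:K3} gives
$$|U_2(x)|\le2\kappa\Big(x^{\nu-1}\sum_{y\le x}y^{\mu+1}\bar c(y)+x^\mu\sum_{y>x}y^\nu\bar c(y)\Big)\le CB(\bar c).$$
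Here the first sum is bounded by Lemma \ref{lem:weight}(iv), and the second by $\sum_{y>x}y^\nu\bar c(y)\le x^{\nu-1}F_{\bar c}(x)$.

\emph{Gronwall's inequality.} Let $\widetilde D=D-Z$ and $W_t=\sum_k|\widetilde D_t(k)|$. The function $\widetilde D(k)$ is absolutely continuous, with derivative $\la f_k,Q(c^N_t)\ra-\la f_k,Q(c_t)\ra$. So for almost every $t<\tau$, the derivative $W'$ is given by \eqref{eq:parts} with $\nabla f=\sgn\widetilde D_t$. For this $f$ we have $U_1(x)\widetilde D_t(x)\le0$ for every $x$. Substituting $D=\widetilde D+Z$ and using \eqref{eq:Bbar}, we get
$$W'\le C(1+b(t))W+CL\|Z\|,\qquad W_0=0.$$
Since $\int_0^{t_1}b\le C+C_2\gamma\log N$, it follows that $W_t\le CL\|Z\|N^{C'\gamma}$ for $t\le\tau$, where $C'$ does not depend on $\gamma$. Choose $\gamma$ with $C'\gamma\le1/20$. On the event in \eqref{eq:noise}, for all $t\le\tau$,
$$\rho_t\le2\max_k|D_t(k)|\le2(W_t+\|Z\|)\le CN^{-3/10}.\qedhere$$
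\end{proof}

We return to the theorem. By \eqref{eq:sbound}, we may take $\gamma$ so small that $s(t_1)\le N^{1/40}$ for large $N$. Apply Lemma \ref{lem:exp} with $\omega=\log\log N$. For large $N$ the threshold defining $\tau_1$ exceeds $N^{-1/4}$, so $\tau\le\tau_1$. By Lemmas \ref{lem:exp} and \ref{lem:stab}, with probability tending to one,
\begin{equation}\label{eq:good}
L_1(t)\le3s(t)\log N<L\quad\text{and}\quad\rho_t\le N^{-1/4}/2\qquad\text{for all }t\le\tau.
\end{equation}
By right continuity, \eqref{eq:good} forces $\tau=t_1$. Together with \eqref{eq:sbound}, this proves the upper bound for $\eps\ge N^{-\gamma}$. For smaller $\eps$ it follows from $L_1\le N$, once $A\ge1/\gamma$.

For the lower bound, consider the $O(\log N)$ numbers $\eta=2^{-j}T_*$, $j\ge0$, that are at least $N^{-\gamma}$. For each of them take $k$ and $\alpha$ from \eqref{eq:goodk}. After decreasing $\gamma$ if necessary, we have for large $N$ and all these $\eta$,
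$$k^2N^{-1/4}\le\alpha/2,\qquad4\alpha^{-1}(k/N)^\beta\le N^{-\beta/2}.$$
By \eqref{eq:Fdiff} and \eqref{eq:good}, with probability tending to one we have $F_{c^N_{T_*-\eta}}(k)\ge\alpha/2$ for all these $\eta$. Apply Lemma \ref{lem:cascade} at each time $T_*-\eta$, with $\alpha/2$ in place of $\alpha$, and take a union bound. Since $2C_4k^{1-\lambda}/\alpha\le2C_3C_4\eta$, we find that, with probability tending to one,
$$L_1(T_*+2C_3C_4\eta)\ge\delta_0\alpha N/2\ge C^{-1}\eta^AN\qquad\text{for all these }\eta.$$
As $L_1$ is nondecreasing, this proves the lower bound for $\eps\ge C'N^{-\gamma}$. For smaller $\eps$ it follows from $L_1\ge1$, once $A\ge1/\gamma$ and $C$ is large. \qed

\subsection{Proof of Lemma \ref{lem:cascade}}\label{sec:cascade}
Mark an amount $\alpha N$ of the mass carried by particles of mass at least $k$. Let $w_i\le x_i$ be the marked mass in particle $i$ at time $t$; marked masses add when particles merge. Define
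$$V_t=\frac1N\sum_iw_ix_i^{-\beta}.$$
Then $V$ is nonnegative and nonincreasing, and $V_0\le\alpha k^{-\beta}$. Let $\Gamma_t\ge0$ be its expected rate of decrease, so that $X_t=V_t-V_0+\int_0^t\Gamma_u\,du$ is a martingale. Each jump of $V$ has size at most $2N^{-\beta}$. Hence
\begin{equation}\label{eq:var}
\E X_t^2\le2N^{-\beta}\alpha k^{-\beta}.
\end{equation}

We bound $\Gamma_t$ from below when $L_1(t)<\delta_0\alpha N$. Let $k_j=kr^j$. Let $n_j$ be the number of particles with mass in $[k_j,k_{j+1})$, and let $v_jN$ be their total marked mass. The classes with $n_j=1$ hold mass at most
$$\sum_{j:\,k_j<\delta_0\alpha N}k_{j+1}\le\frac{r^2}{r-1}\,\delta_0\alpha N=\frac{\alpha N}2.$$
So $\sum^*v_j\ge\alpha/2$, where the star restricts the sum to the classes with $n_j\ge2$.

In such a class, $n_j-1\ge n_j/2\ge v_jN/(2k_{j+1})$. By \eqref{eq:K2}, each of its particles merges with another particle of the class at rate at least $v_jk_j^{\lambda-1}/(2\kappa r)$. Such a merger multiplies the mass $x_i$ by at least $3/2$, and so it lowers $x_i^{-\beta}$ by at least $(1-(2/3)^\beta)k_{j+1}^{-\beta}$. Since $\lambda-1=2\beta$, the Cauchy--Schwarz inequality gives
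$$\Gamma_t\ge\frac1C\sum\nolimits^*k_j^\beta v_j^2\ge\frac{(\alpha/2)^2}{C\sum_{j\ge0}k_j^{-\beta}}\ge\frac{2\alpha^2k^\beta}{C_4}$$
for a suitable constant $C_4$.

Now let $t=C_4k^{1-\lambda}/\alpha$. If $L_1(t)<\delta_0\alpha N$, then the last bound holds throughout $[0,t]$. In that case $\int_0^t\Gamma_u\,du\ge2\alpha k^{-\beta}$, and hence $X_t\ge\alpha k^{-\beta}$. Chebyshev's inequality and \eqref{eq:var} complete the proof. \qed

\subsection{Some examples}
Let $K$ be continuous and homogeneous of degree $\lambda\in(1,2]$, with $K(1,1)>0$ and $K(1,y)=O(y)$ as $y\to\infty$. Writing $K(x,y)=x^\lambda K(1,y/x)$, we see that \eqref{eq:K1} holds with $\nu=1$ and that \eqref{eq:K2} holds for $r$ close to $1$. So Theorems \ref{thm:smol} and \ref{thm:ML} apply to all such kernels.

The kernels $x^\mu y^\nu+x^\nu y^\mu$ with $\mu\le\nu<1$ and $\mu+\nu>1$ also satisfy \eqref{eq:K3}, so all four theorems apply to them. Up to a constant factor, this family includes $(xy)^\alpha$ for $1/2<\alpha<1$. Homogeneity itself is not needed. For the discrete equation and the particle system, the bounds need only hold on the integers, since $K$ can be redefined as $(x\wedge y)^\mu(x\vee y)^\nu$ elsewhere.

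The kernels $x^\alpha y+xy^\alpha$, $0<\alpha\le1$, studied in \cite{fl09} have $\nu=1$. For unit initial masses, (N2) and Theorem \ref{thm:ML}(ii) show that the a priori random gelation time considered there is almost surely equal to $T_*$. Theorem \ref{thm:ML}(i) gives a logarithmic bound on the largest particle before that time.

\end{document}
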